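# Non-Conservative Wasserstein Ambiguity Radii and the Finite-Size Conjecture for Random Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the mean squared 2-Wasserstein distance between the uniform distribution and the empirical measure of $N$ samples up to an error $o(1/N)$. On the flat torus of every dimension $d\ge2$, we prove the finite-size expansion conjectured by Caracciolo, Lucibello, Parisi, and Sicuro, for one and for two samples and with a polynomial remainder. We also treat the square and the three-dimensional cube, whose faces produce an additional logarithmic term. The proof splits the transport cost into a long-range component, which we compute, and a component that depends on the samples only locally. As an application, we identify the asymptotically smallest ambiguity radius that attains a prescribed confidence over a class of distributions supported in a three-dimensional cube.

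## 1. Introduction

Data-driven distributionally robust optimization protects a decision against all distributions in a Wasserstein ball around the empirical measure [23]. The radius should be just large enough for the ball to contain the true distribution with the required confidence, since any excess is paid for in performance. Boskos, Cortés, and Martínez [8] build such balls for the state of a linear system by adding a noise term to a nominal radius. They find the result conservative, list the concentration bounds behind the nominal radius as the first cause, and tune the radius by hand in their simulations.

The smallest valid nominal radius is a quantile of the empirical Wasserstein distance. In low dimensions, the quantiles of its square differ from each other only at order $1/N$, which is far below their common leading term. Calibrating the ball therefore requires the mean to within $o(1/N)$. The value of the mean at this precision is the subject of a conjecture from statistical physics, which we prove here.

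*Literature review:* The order of the empirical transport cost is classical [1, 16]. Its leading constant is studied for $d\ge3$ in [5, 12, 20, 21, 22] and for $d=2$ in [3, 4]. The fluctuations of the quadratic cost on the torus are the subject of the recent works [13, 14].

Much less is known about the mean beyond its leading term. By formally linearizing the Monge–Ampère equation, Caracciolo, Lucibello, Parisi, and Sicuro [9] predicted that the expected quadratic cost of matching two sets of $N$ uniform points on the torus is

$$
\frac{\ln N}{2\pi}+\text{const}+o(1)\quad(d=2),\qquad 
\text{const}\cdot N^{1-2/d}+\frac{\zeta_d(1)}{2\pi^2}+o(1)\quad(d\ge3),
\tag{1.1}
$$

where $\zeta_d$ is the Epstein zeta function. The dependence of the planar constant on the domain was predicted in [6]. For $d=2$, the logarithmic term was established in [3], and the remainder in the one-sample problem was reduced in [2] and then to $O(\ln\ln N)$ in [19]. For $d\ge3$, the order of the correction is listed as an open problem in [21]. To our knowledge, (1.1) has not previously been proved in any dimension $d\ge 2$.

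*Statement of contributions:* Our main contribution, Theorem 5.5, proves (1.1) and its one-sample counterpart for every $d\ge2$, with remainder $O(N^{-1/d+\delta})$ for every $\delta>0$. Our second contribution is the corresponding expansion on the square, where it confirms a prediction of [6], and on the three-dimensional cube. Our third contribution, Corollary 6.2, is an ambiguity radius whose asymptotic worst-case confidence is exactly the prescribed one.

The central step is to penalize only the long wavelengths of the Kantorovich potential. This makes the nonlinear transport problem exponentially local, and changes its value by an amount that linear theory computes accurately. The penalty adapts the massive regularization of stochastic homogenization [17], and the resulting lattice sums are evaluated by Ewald's method. We reduce two samples to one with an identity of Xu [26].

## 2. Preliminaries

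This section fixes notation and collects the transport and probability facts that we use.

*Notation:* Throughout, $d\ge2$, and $C,c>0$ are constants depending only on $d$. The domain $\Omega$ is either the flat torus $\mathbb R^d/\mathbb Z^d$ or the cube $[0,1]^d$. For $L\ge2$, let $\Omega_L:=L\Omega$ and $V:=L^d$. We extend functions and measures from $\Omega_L$ to $\mathbb R^d$ by periodicity for the torus and by repeated reflection for the cube. We call these extensions *symmetric*; in both cases they are $2L$-periodic. Unless stated otherwise, integrals and norms refer to $\Omega_L$. For a measure, $\|\cdot\|_1$ is the total variation.

Let $\{e_k\}$ be the real orthonormal trigonometric basis of $L^2(\Omega_L)$, indexed by $k\in\frac{2\pi}L\mathbb Z^d$ for the torus and, with Neumann conditions, by $k\in\frac\pi L\mathbb N_0^d$ for the cube. Then $-\Delta e_k=|k|^2e_k$ and $\|D^je_k\|_\infty\le C|k|^jV^{-1/2}$ for $j\le2$. We write $f_k:=\int e_kf$. The heat semigroup $P_t=e^{t\Delta}$ satisfies, for bounded $2L$-periodic $f$,

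$$
\|D^jP_tf\|_\infty\le Ct^{-j/2}e^{-ct/L^2}\|f\|_\infty,\qquad j=1,2,3. \tag{2.1}
$$

We denote by $\zeta_j$ the meromorphic continuation of $z\mapsto\sum_{n\in\mathbb Z^j\setminus0}|n|^{-2z}$.

*Optimal transport:* For measures of equal mass, $W_2^2$ is the least integral of the squared distance over their couplings. A bounded function $\varphi$ on $\mathbb R^d$ is *admissible* if $u:=|x|^2/2-\varphi$ is convex. We then set

$$
T:=\nabla u=x-\nabla\varphi,\qquad \varphi^c(y):=\inf_x\{|x-y|^2/2-\varphi(x)\}=|y|^2/2-u^*(y).
$$

The symmetric admissible functions of mean zero are $CL$-Lipschitz and form a convex set $\mathcal K$, compact in the uniform norm. For a positive density $\rho$ and a measure $\omega$ of the same mass, Kantorovich duality and Brenier's theorem [10, 25] give

$$
W_2^2(\rho,\omega)=2\max_{\varphi\in\mathcal K}\Big\{\int\varphi\rho+\int\varphi^c\,d\omega\Big\}. \tag{2.2}
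$$

The maximizer is unique, and we call it the *potential* of $(\rho,\omega)$. It satisfies $T_\#\rho=\omega$ and $W_2^2(\rho,\omega)=\int|\nabla\varphi|^2\rho$. For the cube, reflection does not alter $\varphi^c$, because the image of $x\in\Omega_L$ nearest to $y\in\Omega_L$ is $x$ itself.

*Probability theory:* The Efron–Stein inequality bounds the variance of a function of independent variables by the sum of the mean squared changes caused by resampling one variable. We also use the following form of Xu's averaging identity [26]. A proof is included in the Appendix.

**Lemma 2.1** ***(Averaging identity).*** *Let $\mu^N$ be the empirical measure of $N$ independent samples from a distribution $\mu$ on $\Omega$, let $y_1,\dots,y_N\in\Omega$, and let $(p_1,\dots,p_N)$ be uniform on the probability simplex. Then*

$$
\mathbb E\,W_2^2\Big(\mu^N,\frac1N\sum_j\delta_{y_j}\Big)=\mathbb E\,W_2^2\Big(\mu,\sum_jp_j\delta_{y_j}\Big).
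$$

## 3. Problem formulation

Let $\mu$ be uniform on $\Omega$, and let $\mu^N,\nu^N$ be independent empirical measures of $N$ samples from $\mu$. The one- and two-sample costs are

$$
\mathcal C_1(N):=N\,\mathbb E\,W_2^2(\mu^N,\mu),\qquad \mathcal C_2(N):=N\,\mathbb E\,W_2^2(\mu^N,\nu^N).
$$

The first governs the nominal ambiguity radius, and the second is the matching cost in (1.1). Both lie in $[0,dN]$. We denote by $\overline{\mathcal C}_s(t)$ the average of $\mathcal C_s(n)$ over a Poisson variable $n$ of mean $t$, with $\mathcal C_s(0):=0$. One model covers both costs.

**Assumption 3.1** ***(Sampling model).*** *Fix $s\in\{1,2\}$. The points $y_1,\dots,y_n$ are uniform on $\Omega_L$. The masses $m_1,\dots,m_n$ equal one if $s=1$ and are standard exponential if $s=2$. All these variables are independent.*

Thus $\mathbb E m_i=1$ and $\mathbb E m_i^2=s$. Set $\omega:=\sum_i m_i\delta_{y_i}$ and $\bar\rho:=\omega(\Omega_L)/V$. We write $\mathbb P_n,\mathbb E_n$ when $n$ is fixed, and $\mathbb P_*,\mathbb E_*$ when $n$ is Poisson with mean $V$. Normalized exponential masses are uniform on the simplex and independent of their sum. Hence Lemma 2.1 and scaling give

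$$
L^2\mathcal C_s(n)=\mathbb E_nW_2^2(\bar\rho,\omega). \tag{3.1}
$$

*Problem statement:* We seek expansions of $\mathcal C_s(N)$ with vanishing remainder and, from them, a nominal ambiguity radius with exact asymptotic confidence.

Section 4 develops the deterministic estimates, Section 5 derives the expansions, and Section 6 constructs the radius.

## 4. Stability and locality of transport maps

We first compare two transport maps. For admissible $K$-Lipschitz functions $\varphi_0,\varphi_1$, set

$$
h:=\varphi_1-\varphi_0,\qquad H:=\varphi_0^c-\varphi_1^c,\qquad U_j:=H\circ T_j,
$$

and note that $\sup|H|\le\sup|h|$. The three lemmas of this section are proved in the Appendix.

**Lemma 4.1** ***(Coercivity along lines).*** *Almost everywhere, $U_1\le h\le U_0$. Let $\Theta\in C^1(\mathbb R)$ have positive derivative. For almost every line parallel to the $i$th axis and every segment $I$ of that line,*

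$$
\Big(\int_I|\partial_ih|\Big)^2\min_{[-M,M]}\Theta'\le(|I|+2K)\int_I\big(\Theta(U_0)-\Theta(U_1)\big),
$$

*where $M$ is the supremum of $|h|$ on the line.*

A logarithmic choice of $\Theta$, in the spirit of elliptic estimates with measure data [7], gives a nearly Lipschitz stability bound. See [11] for related Hölder bounds in $L^2$.

**Lemma 4.2** ***($L^1$ stability).*** *If $\varphi_j$ is the potential of $(\rho_j,\omega_j)$ and $\rho_j\ge1/2$ for $j=0,1$, then*

$$
\|\nabla\varphi_0-\nabla\varphi_1\|_1\le CL\ln L\,\big(1+\|\rho_0-\rho_1\|_1+\|\omega_0-\omega_1\|_1\big).
$$

Now let $\varphi$ be the potential of $(\rho,\omega)$, where both measures have mean density $\bar\rho$. Taylor's formula for a test function in $T_\#\rho=\omega$ gives the exact distributional identity

$$
\bar\rho\,\Delta\varphi=\omega-\rho-\operatorname{div}\big((\rho-\bar\rho)\nabla\varphi\big)-\operatorname{div}\operatorname{div}S, \tag{4.1}
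$$

where $S:=\int_0^1(1-t)\,(x-t\nabla\varphi)_\#(\rho\,\nabla\varphi\otimes\nabla\varphi)\,dt$. A shift of length at most $K$ leaves the heat kernel at time $K^2$ below a constant multiple of the kernel at time $2K^2$. Therefore

$$
\|P_{K^2}S\|_\infty\le CK^2\qquad\text{if }\rho\le3\text{ and }\|\nabla\varphi\|_\infty\le K. \tag{4.2}
$$

This leads to a displacement bound of the kind developed in [18], for which we give a direct proof.

**Lemma 4.3** ***(Uniform displacement bound).*** *Suppose that $\bar\rho\in[1/2,2]$, $1\le\kappa\le L/4$, and*

$$
\|\nabla\Delta^{-1}P_1(\omega-\bar\rho)\|_\infty\le\kappa,\qquad\|\rho-\bar\rho\|_\infty\le\kappa/L.
$$

*Then $\|\nabla\varphi\|_\infty\le C\kappa\ln L$.*

The next result shows that transport becomes local once the source density reacts to the long wavelengths of the potential. Given $R\ge1$, set

$$
\eta:=P_{R^2},\qquad\eta_k:=e^{-R^2|k|^2},\qquad\tau:=R^{-2}.
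$$

**Proposition 4.4** ***(Exponential locality).*** *For $j=0,1$, let $\varphi_j$ be admissible, $R$-Lipschitz, and bounded in absolute value by $\Lambda\ge R$. Assume that $\rho_j:=1-\tau\eta^2\varphi_j$ takes values in $[1/2,2]$, and that the measures $\omega_j:=(T_j)_\#\rho_j$ agree on $\{|y|<\ell\}$. Then the two numbers*

$$
\int_{[-1/2,1/2]^d}\big(\rho_j|\nabla\varphi_j|^2+\tau(\eta\varphi_j)^2\big),\qquad j=0,1,
$$

*differ by at most $C\Lambda^Ce^{-c\ell/R}$.*

*Proof.* Here integrals are over $\mathbb R^d$. For $a\in(0,1]$, let $\chi(x):=e^{-a|x|/R}$ and define the finite quantities

$$
\Gamma:=\int\chi\,(U_0-U_1),\qquad A:=\tau\int\chi h^2,\qquad B:=\tau\int\chi(\eta h)^2.
$$

Join $x$ to $x+z$ one coordinate at a time and apply Lemma 4.1 with $\Theta$ the identity. This gives

$$
\int\chi\,|h(\cdot+z)-h|^2\le C(R+|z|)^2e^{|z|/R}\,\Gamma.
$$

Averaging in $z$ against the kernel of $\eta$ yields $\tau\int\chi(h-\eta h)^2\le C\Gamma$, and hence

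$$
A\le C(\Gamma+B). \tag{4.3}
$$

On a segment $I$ of length $R$, the weight $\chi$ varies by at most a factor $e$, and $\sup_I|h|\le(R^{-1}\int_Ih^2)^{1/2}+\int_I|\partial_ih|$. Partitioning lines into such segments and using Lemma 4.1 again, we get

$$
R^{-1}\int\chi|h||\nabla h|\le C(A+\Gamma). \tag{4.4}
$$

Write $\chi_j:=\chi\circ T_j$. Since $\rho_0-\rho_1=\tau\eta^2h$,

$$
\begin{aligned}
\int\chi H\,d(\omega_0-\omega_1)={}&\int\big[\chi_0\rho_0(U_0-h)+\chi_1\rho_1(h-U_1)\big]\\
&+\int\rho_1h(\chi_0-\chi_1)+\tau\int\eta(\chi_0h)\,\eta h.
\end{aligned}
$$

The first term on the right is at least $c\Gamma$. We have $|\chi_0-\chi_1|\le CaR^{-1}\chi|\nabla h|$, so by (4.4) the second is at least $-Ca(A+\Gamma)$. For the third, note that

$$
|\chi_0(x+z)-\chi(x)|\le a\,\chi(x)\,e^{1+|z|/R}.
$$

Convolution with the kernel of $\eta$ multiplied by $e^{|z|/R}$ is bounded on $L^2(\chi\,dx)$, uniformly in $a$ and $R$. Thus the third term is at least $B-CaA$.

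By (4.3), fixing $a$ small in terms of $d$ gives

$$
A+\Gamma\le C\Big|\int\chi H\,d(\omega_0-\omega_1)\Big|\le C\Lambda R^de^{-c\ell/R}.
$$

On the unit cube, the $L^1$ norm of $\nabla h$ is at most $C(R\Gamma)^{1/2}$ by Lemma 4.1, and those of $\eta h$ and $\eta^2h$ are at most $CRA^{1/2}$. The two integrands in the statement differ by at most $C(R|\nabla h|+|\eta^2h|+\Lambda|\eta h|)$, which proves the claim. ∎

## 5. Finite-size expansion of the transport cost

From now on, $d\le3$ whenever $\Omega$ is the cube. Fix $\varepsilon>0$, small in terms of $d$. For large $L_0$, choose

$$
R:=L_0^{1-\varepsilon},\qquad\ell:=L_0^{1-\varepsilon/2},\qquad L\in[L_0,4L_0].
$$

We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le C_\varepsilon L^{C\varepsilon}Y$. The constant $C$ in the exponent does not depend on $\varepsilon$. A quantity is *negligible* if it is $O(L^{-A})$ for every $A$. Our error scale and our window of sample sizes are

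$$
D:=\begin{cases}L&\text{on the torus},\\ L^{d/2}&\text{on the cube},\end{cases}
\qquad \mathcal W:=\{n:|n-V|\le\sqrt V\ln V\}.
$$

A sample is *regular* if $|\bar\rho-1|\le L^\varepsilon V^{-1/2}$ and $\|\nabla\Delta^{-1}P_1(\omega-\bar\rho)\|_\infty\le L^\varepsilon$. The next lemma is proved in the Appendix.

**Lemma 5.1** ***(Regular samples).*** *The probability of an irregular sample is negligible under $\mathbb P_n$, uniformly for $n\in\mathcal W$, and hence also under $\mathbb P_*$.*

By Cauchy–Schwarz, irregular samples contribute negligibly to the expectation of any variable whose second moment is polynomially bounded in $L$. We use this without further comment.

### 5.1. Long-range component

For a regular sample and $t\in[0,\tau]$, define

$$
F_t:=\max_{\varphi\in\mathcal K}\Big\{2\int\varphi^c\,d\omega-t\|\eta\varphi\|_2^2\Big\}.
$$

By (2.2), $F_0=W_2^2(\bar\rho,\omega)$. The maximizer $\varphi_t$ is unique, by strict concavity when $t>0$. As a maximum of affine functions, $F_t$ is convex in $t$, and

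$$
F_0-F_\tau=\int_0^\tau\|\eta\varphi_t\|_2^2\,dt,\qquad\|\eta\varphi_t\|_2\le\|\eta\varphi_0\|_2. \tag{5.1}
$$

Lemma 4.3 gives $F_0\prec V$, and comparison with $\varphi=0$ gives $t\|\eta\varphi_t\|_2^2\le F_0$. Therefore $\rho_t:=\bar\rho-t\eta^2\varphi_t$ satisfies

$$
\|\rho_t-\bar\rho\|_\infty\le CtR^{-d/2}\|\eta\varphi_t\|_2\prec L^{-1}.
$$

In particular, $\rho_t\in[1/2,2]$. Perturb $\varphi_t$ toward any $\varphi\in\mathcal K$. By concavity of the $c$-transform, optimality implies

$$
\int(\varphi^c-\varphi_t^c)\,d\omega+\int(\varphi-\varphi_t)\rho_t\le0.
$$

Thus $\varphi_t$ is the potential of $(\rho_t,\omega)$. Using Lemma 4.3 once more, we obtain, uniformly in $t$,

$$
\|\nabla\varphi_t\|_\infty\prec1,\qquad F_t=\int\rho_t|\nabla\varphi_t|^2+t\|\eta\varphi_t\|_2^2. \tag{5.2}
$$

We now show that the cost removed by the penalty is an explicit quadratic form, up to an error much smaller than $L^2$.

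**Proposition 5.2** ***(Cost of the long wavelengths).*** *For $k\ne0$, let $q(k):=|k|^{-2}-(|k|^2+\tau\eta_k^2)^{-1}$. Uniformly for $n\in\mathcal W$,*

$$
\mathbb E_n\Big[\mathbf 1_{\rm regular}\,\Big|F_0-F_\tau-\sum_{k\ne0}q(k)\,\omega_k^2\Big|\Big]\prec D.
$$

*Proof.* Define the Taylor remainders

$$
\sigma_{t,k}:=|k|^{-2}\int\big[e_k(x-\nabla\varphi_t)-e_k(x)+\nabla e_k\cdot\nabla\varphi_t\big]\rho_t .
$$

For $t=0$ this makes sense for every sample, with $\varphi_0$ the potential of $(\bar\rho,\omega)$. Testing $(T_t)_\#\rho_t=\omega$ with $e_k$ gives

$$
(|k|^2+t\eta_k^2)\,\varphi_{t,k}=-\omega_k+|k|^2\sigma_{t,k}-\int(\rho_t-1)\nabla e_k\cdot\nabla\varphi_t.
$$

Let $\psi_t$ have mean zero and coefficients $\psi_{t,k}:=-\omega_k/(|k|^2+t\eta_k^2)$. Since $|k|\ge\pi/L$ and $\|\nabla e_k\|_2=|k|$, we get from (5.2) that

$$
|\varphi_{t,k}-\psi_{t,k}|\prec|\sigma_{t,k}|+L\|\rho_t-1\|_2. \tag{5.3}
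$$

Consider two pairs $(\varphi,\rho)$ and $(\varphi',\rho')$ with gradients $O_\prec(1)$ and densities at most $2$. By the bound on $D^2e_k$, their remainders satisfy, uniformly in $k$,

$$
|\sigma_k-\sigma_k'|\prec V^{-1/2}\big(\|\nabla\varphi-\nabla\varphi'\|_1+\|\rho-\rho'\|_1\big). \tag{5.4}
$$

We claim that $\mathbb E_n\sigma_{0,k}^2\prec D^2$, uniformly in $k$. For every sample, $|\sigma_{0,k}|\le C\bar\rho V^{1/2}\|\nabla\varphi_0\|_\infty^2$, which proves the claim for the cube. On the torus, translating the sample by a vector $z$ with $k\cdot z=\pi$ reverses the sign of $\sigma_{0,k}$, so its mean is zero. Now resample one pair $(y_i,m_i)$. If both samples are regular, then by (5.4) and Lemma 4.2 the remainder changes by

$$
O_\prec\big(V^{-1/2}L(1+m_i+m_i')\big).
$$

The Efron–Stein inequality gives the claim.

Next set

$$
Y^2:=\sum_{k\ne0}\eta_k^2|k|^{-4}\omega_k^2,\qquad Z^2:=\sum_{k\ne0}\eta_k^2\sigma_{0,k}^2,\qquad X:=Y+Z+L.
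$$

We have $\sum_k\eta_k^2\prec1$ and $\mathbb E_n\omega_k^2=sn/V$. Consequently $\mathbb E_nZ^2\prec D^2$ and $\mathbb E_nX^2\prec L^4$.

For a regular sample, (5.3) at $t=0$ and (5.1) give $\|\eta\varphi_t\|_2\prec X$. Hence $\|\rho_t-\bar\rho\|_2\prec X/L^2$. Lemma 4.2 and (5.4) then yield $|\sigma_{t,k}-\sigma_{0,k}|\prec L+X/L$. Substituting in (5.3),

$$
\|\eta(\varphi_t-\psi_t)\|_2\prec Z+L+X/L.
$$

Finally, $\|\eta\psi_t\|_2\le Y$ and $\int_0^\tau\|\eta\psi_t\|_2^2\,dt=\sum_{k\ne0}q(k)\omega_k^2$. By (5.1), the difference in the statement is

$$
O_\prec\big(L^{-2}X(Z+L+X/L)\big).
$$

Its expectation is $O_\prec(D)$ by Cauchy–Schwarz. ∎

The Epstein zeta function enters through the sum of the weights $q(k)$. We extend them by $q(0):=-R^2$, a choice explained by (5.7) below. The next lemma is proved in the Appendix.

**Lemma 5.3** ***(Lattice sums).*** *Let $\Sigma_j(L):=\sum_{k\in\frac{2\pi}L\mathbb Z^j}q(k)$, so that $\Sigma_0=-R^2$. There are constants $a_j$, depending only on $j$, such that for $L\in[L_0,8L_0]$ and up to negligible errors,*

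$$
\Sigma_j(L)=a_jR^{2-j}L^j+\frac{\zeta_j(1)}{4\pi^2}L^2\quad(j\ne0,2),\qquad
\Sigma_2(L)=\frac{L^2}{4\pi}\ln\frac{L^2}{R^2}+a_2L^2.
$$

Let $\Sigma_\Omega(L)$ be the sum of $q$ over all indices of the basis $\{e_k\}$. On the torus it equals $\Sigma_d(L)$. Since $q$ is even in each coordinate, on the cube

$$
\Sigma_\Omega(L)=2^{-d}\sum_{j=0}^d\binom dj\Sigma_j(2L). \tag{5.5}
$$

### 5.2. Local component

For a regular sample, let $\tilde\varphi:=\varphi_\tau+R^2(1-\bar\rho)$. Then $\rho_\tau=1-\tau\eta^2\tilde\varphi$, so $\tilde\varphi$ satisfies the hypotheses of Proposition 4.4 with $\Lambda=CL^2$. Define

$$
g_x:=\int_{x+[-1/2,1/2]^d}\big(\rho_\tau|\nabla\tilde\varphi|^2+\tau(\eta\tilde\varphi)^2\big),\qquad\mathcal E:=\int_{\Omega_L}g_x\,dx,
$$

and set both to zero for irregular samples. Note that $0\le g_x\le CL^4$.

By symmetry and (5.2), regular samples satisfy $\mathcal E=F_\tau+R^2V(1-\bar\rho)^2$. Also, $\sum_{k\neq0}q(k)\prec L^2$, and $n/V-1\prec L^{-1}$ for $n\in\mathcal W$. Thus (3.1) and Proposition 5.2 give, for $n\in\mathcal W$,

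$$
L^2\mathcal C_s(n)=\mathbb E_n\mathcal E-R^2\,\frac{(n-V)^2+(s-1)n}{V}+s\sum_{k\ne0}q(k)+O_\prec(D). \tag{5.6}
$$

The fraction has Poisson average $s$, so

$$
L^2\,\overline{\mathcal C}_s(V)=\mathbb E_*\mathcal E+s\,\Sigma_\Omega(L)+O_\prec(D). \tag{5.7}
$$

We do not compute the expectation of $\mathcal E$. Locality determines its dependence on $L$ and $n$, which is all that we need.

**Proposition 5.4** ***(Polynomial structure of the local cost).***

1. *Up to a negligible error, $\mathbb E_*\mathcal E$ is a polynomial in $L\in[L_0,4L_0]$ of degree at most $d$, with coefficients depending on $L_0$. On the torus it is $gL^d$ for some $g$. On the cube, the coefficient of $L^d$ is the same $g$.*
2. *There is $J=J(d,\varepsilon)\ge3$ such that, for each $L$, the function $n\mapsto\mathbb E_n\mathcal E$ is within $O(1)$ on $\mathcal W$ of a polynomial of degree less than $J$.*

*Proof.* (1) Under $\mathbb P_*$, the sample is a marked Poisson process of unit intensity. On the cube, the law of the extended measure $\omega$ within distance $\ell$ of $x$ depends, up to translation and reflection, only on the numbers

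$$
z_i:=\min\{x_i,L-x_i,\ell\}.
$$

On the torus it is the law obtained when all $z_i=\ell$. Couple any two samples with the same $z$ so that they agree on this ball. Proposition 4.4 and Lemma 5.1 show that $\mathbb E_*g_x=G(z)$ up to a uniformly negligible error, where $G$ is the value for $L=L_0$.

On the torus, integration gives $G(\ell,\dots,\ell)L^d$. On the cube, split each coordinate interval into two pieces of length $\ell$ and one of length $L-2\ell$. The integral is then a polynomial in $L-2\ell$ with leading coefficient $G(\ell,\dots,\ell)$.

(2) Let $B_x\subset\Omega_L$ consist of the points within distance $\ell$ of $x$ in every coordinate. Its volume fraction $p$ is comparable to $L^{-d\varepsilon/2}$. The sample in $B_x$ determines the extended measure within distance $\ell$ of $x$.

Let $\bar g_x$ be the $\mathbb P_*$-conditional expectation of $g_x$ given the sample in $B_x$ and the event of regularity. Set it to zero where this event has conditional probability zero. By Proposition 4.4, $g_x-\bar g_x$ is negligible on regular samples, almost surely under $\mathbb P_*$ and hence under each $\mathbb P_n$.

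Given the number of points in $B_x$, the law of the sample there does not depend on $n$. Therefore, for $n\in\mathcal W$ and up to a negligible error,

$$
\mathbb E_ng_x=b(n):=\mathbb E f(\operatorname{Bin}(n,p)),
$$

where $|f|\le CL^4$ and $f$ does not depend on $n$.

Let $\partial$ denote the forward difference. Then $\partial^Jb(n)=p^J\,\mathbb E(\partial^Jf)(\operatorname{Bin}(n,p))$. Split the binomial variable into $J$ independent binomial variables of nearly equal size. By unimodality, the first difference of each mass function has $\ell^1$ norm twice its maximum, which is at most $C_J(Vp)^{-1/2}$. Summation by parts gives

$$
|\partial^Jb(n)|\le C_JL^4(p/V)^{J/2}.
$$

Integrate over $x$ and apply Newton's interpolation formula on $\mathcal W$. The distance from $\mathbb E_n\mathcal E$ to a polynomial of degree less than $J$ is at most $C_JL^{d+4}(L^{-d\varepsilon/4}\ln V)^J$. This is $O(1)$ for large enough $J$. ∎

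### 5.3. Overall expansion

Combining the two components yields the main result.

**Theorem 5.5** ***(Finite-size expansion).*** *For $d\ge2$ and $s\in\{1,2\}$, there are constants $c_{d,s}$ and $\gamma_s$ such that the following hold for every $\delta>0$.*

1. *On the torus,*

$$
\mathcal C_s(N)=\begin{cases}\dfrac{s\ln N}{4\pi}+c_{2,s}+O(N^{-1/2+\delta}),&d=2,\\[3mm] c_{d,s}N^{1-2/d}+\dfrac{s\,\zeta_d(1)}{4\pi^2}+O(N^{-1/d+\delta}),&d\ge3.\end{cases}
$$

2. *On the square,*

$$
\mathcal C_s(N)=\frac{s\ln N}{4\pi}+c_{2,s}+s\Big(\frac{\ln2}{2\pi}+\frac16\Big)+O(N^{-1/2+\delta}).
$$

3. *On the three-dimensional cube,*

$$
\mathcal C_s(N)=c_{3,s}N^{1/3}+\frac{s\ln N}{4\pi}+\gamma_s+O(N^{-1/6+\delta}).
$$

*Proof.* Write the errors $O_\prec(D)$ in (5.6) and (5.7) as $O(L^\alpha)$, where $L^\alpha=DL^{C\varepsilon}$ and $1<\alpha<2$.

*Step 1: Poisson sample size.* On the torus with $d\ge3$, define

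$$
\Psi(L):=L^2\Big(\overline{\mathcal C}_s(L^d)-\frac{s\,\zeta_d(1)}{4\pi^2}\Big).
$$

In the other three cases, define

$$
\Psi(L):=L^2\Big(\overline{\mathcal C}_s(L^d)-\frac{s\ln L^d}{4\pi}\Big).
$$

For the square and the cube, the subtracted logarithm is exactly the one in the term $j=2$ of (5.5).

By (5.7), Lemma 5.3, and Proposition 5.4(1), there is a polynomial $p_{L_0}$ of degree at most $d$ with $\Psi=p_{L_0}+O(L_0^\alpha)$ on $[L_0,4L_0]$. On the torus it is a multiple of $L^d$. By (5.5), the leading coefficients for the cube and the torus agree when $d=3$. When $d=2$, they differ by

$$
s\Big(\frac{\ln4}{4\pi}+\frac{2\zeta_1(1)}{4\pi^2}\Big)=s\Big(\frac{\ln 2}{2\pi}+\frac16\Big).
$$

The polynomials $p_{L_0}$ and $p_{2L_0}$ differ by $O(L_0^\alpha)$ on $[2L_0,4L_0]$. By equivalence of norms, their coefficients of $L^j$ differ by $O(L_0^{\alpha-j})$. Let $L_0$ run through the powers of two. For $j\ge2$, the coefficients converge to limits $b_j$ with error $O(L_0^{\alpha-j})$. For $j\le1$, they are themselves $O(L_0^{\alpha-j})$. Therefore

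$$
\Psi(L)=\sum_{j=2}^db_jL^j+O(L^\alpha).
$$

The $b_j$ do not depend on $\varepsilon$, because $\Psi$ does not. We have shown that

$$
\overline{\mathcal C}_s(t)=\Phi(t)+O(t^{(\alpha-2)/d}), \tag{5.8}
$$

where $\Phi$ is the expansion in the statement without its remainder.

*Step 2: Fixed sample size.* Take $L=L_0=N^{1/d}$. By (5.6) and Proposition 5.4(2), there is a polynomial $Q$ of degree less than $J$ with $\mathcal C_s=Q+O(L^{\alpha-2})$ on $\mathcal W$. It is $O(N)$ there, and hence $O(N(1+|n-N|)^J)$ everywhere.

For $|t-N|\le\sqrt N$, a Poisson variable $n_t$ of mean $t$ leaves $\mathcal W$ with negligible probability. Thus

$$
\overline{\mathcal C}_s(t)=\mathbb EQ(n_t)+O(L^{\alpha-2}).
$$

On this range of $t$, the function $\Phi$ is within $O(L^{-2})$ of its tangent at $N$. Let $Q_1$ be $Q$ minus this tangent. Poisson averaging preserves affine functions, so (5.8) gives $\mathbb EQ_1(n_t)=O(L^{\alpha-2})$.

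In the variables $(n-N)/\sqrt N$ and $(t-N)/\sqrt N$, Poisson averaging is a linear map on polynomials of degree less than $J$. By convergence of moments, it tends as $N\to\infty$ to convolution with a standard Gaussian, which is invertible on this space. Its inverse is therefore uniformly bounded for large $N$. It follows that $Q_1(N)=O(L^{\alpha-2})$, that is,

$$
\mathcal C_s(N)=\Phi(N)+O(L^{\alpha-2}).
$$

Choosing $\varepsilon$ small in terms of $\delta$ completes the proof. ∎

**Remark 5.6** ***(Interpretation of the constants).*** Part 1 with $s=2$ is the conjecture (1.1). For $d=3$, its correction is $\zeta_3(1)/(2\pi^2)\approx-0.4516$. The constants $c_{d,s}$ and $\gamma_s$ involve transport at the scale of the sample spacing, and we do not obtain closed forms for them. □

## 6. Application to non-conservative ambiguity radii

Here we turn the expansion of the mean into an expansion of quantiles. For $d\in\{2,3\}$, let $\lambda_j$ be the nonzero eigenvalues of $-\Delta$ on $\Omega$, with Neumann conditions on the cube. For independent standard Gaussian variables $\xi_j$, set

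$$
\Xi:=\sum_j\frac{\xi_j^2-1}{\lambda_j}.
$$

The series converges in $L^2$, and $\Xi$ has a continuous distribution function with unique quantiles.

### 6.1. Fluctuations around the mean

Fluctuations on the torus are treated in [14]. We claim no novelty for the following limit law, and include a short proof that covers the cube. What Theorem 5.5 adds is the expansion of its centering.

**Proposition 6.1** ***(Limit law).*** *For $d\in\{2,3\}$, the variable $NW_2^2(\mu^N,\mu)-\mathcal C_1(N)$ converges in distribution to $\Xi$.*

*Proof.* Take $s=1$ and $n=V=N$, so that $NW_2^2(\mu^N,\mu)=F_0/L^2$ with $F_0=W_2^2(1,\omega)$. Let $\varphi$ be the potential. For regular samples and large $L$, Lemma 4.3 gives $\|\nabla\varphi\|_\infty\le K:=L^{2\varepsilon}$. Define

$$
w:=(-\Delta)^{-1}P_{2K^2}(\omega-1),\qquad Q:=\int w\,d\omega.
$$

By (2.1), (4.1), and (4.2), $\|P_{2K^2}\varphi+w\|_\infty\le CK^2\ln L$. The Lipschitz bound shows that $\varphi-P_{2K^2}\varphi$ and $\varphi+\varphi^c$ are $O(K^2)$. Hence $\|\varphi^c-w\|_\infty\prec1$.

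Resample one point and mark the new quantities with primes. By (2.2), $F_0'-F_0$ lies between $2\int\varphi^c\,d(\omega'-\omega)$ and $2\int(\varphi')^c\,d(\omega'-\omega)$. Also,

$$
Q'-Q=\int(w+w')\,d(\omega'-\omega),\qquad\|w-w'\|_\infty\le C\ln L.
$$

Thus $F_0-Q$ changes by $O_\prec(1)$ when both samples are regular. The Efron–Stein inequality gives $\operatorname{Var}(F_0-Q)\prec V$, so this variance is $o(L^4)$.

Finally, $Q/L^2=\sum_{k\ne0}v_k\omega_k^2$ with $v_k:=e^{-2K^2|k|^2}/(L|k|)^2$. Any fixed finite family of the coefficients $\omega_k$ converges to independent standard Gaussians. Separating diagonal and off-diagonal pairs of sample points, we get

$$
\operatorname{Var}\Big(\sum_{L|k|>A}v_k\omega_k^2\Big)\le C\sum_{L|k|>A}v_k^2+\frac CN\Big(\sum_{k\ne0}v_k\Big)^2\le CA^{d-4}+CL^{d-4}\ln^2L.
$$

Letting $N\to\infty$ and then $A\to\infty$ proves the result. ∎

### 6.2. Smallest nominal radius

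Let $\mathcal P$ be the class of distributions that have a Hölder continuous density, bounded away from zero, on some convex domain contained in $[0,1]^3$. Given $\beta\in(0,1)$, let $z_\beta$ be the $(1-\beta)$-quantile of $\Xi$ for the three-dimensional cube. For large $N$, define

$$
r_N(\beta)^2:=c_{3,1}N^{-2/3}+\frac{\ln N}{4\pi N}+\frac{\gamma_1+z_\beta}N.
$$

**Corollary 6.2** ***(Ambiguity radius with exact confidence).*** *For every $P\in\mathcal P$, with empirical measure $P^N$,*

$$
\lim_{N\to\infty}\mathbb P\big(W_2(P^N,P)\le r_N(\beta)\big)\ge1-\beta,
$$

*with equality for the uniform distribution on the cube. Conversely, if deterministic radii $r_N'$ have asymptotic confidence at least $1-\beta$ for every $P\in\mathcal P$, then $(r_N')^2\ge r_N(\beta)^2-o(1/N)$.*

*Proof.* Theorem 5.5 and Proposition 6.1 give equality for the uniform distribution. Applied to this distribution, they also give the converse.

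Let $P\in\mathcal P$ have any other density $f$. By [21, Theorems 1.1 and 1.2],

$$
N^{2/3}\,\mathbb EW_2^2(P^N,P)\to c_*\int f^{1/3},
$$

where $c_*>0$ does not depend on $P\in\mathcal P$. The uniform case identifies $c_*=c_{3,1}$, and strict concavity gives $\int f^{1/3}<1$.

The distance $W_2(P^N,P)$ is an $N^{-1/2}$-Lipschitz function of the sample. The Poincaré inequality for $P$ tensorizes, so this distance has variance $O(1/N)$. Its mean lies below $r_N(\beta)$ by a positive multiple of $N^{-1/3}$. By Chebyshev's inequality, the confidence tends to one. ∎

**Remark 6.3** ***(Use with dynamic data).*** In [8], the nominal radius enters the overall guarantee only through the probability that it bounds the distance between the true and empirical state distributions. Suppose that the state lies in a three-dimensional cube of side $a$ and that its rescaled distribution belongs to $\mathcal P$. For the 2-Wasserstein distance, one may then use the nominal radius $a\,r_N(\beta_{\rm nom})$ and keep the noise radius. The resulting guarantee is asymptotic, whereas that of [8] holds for every $N$. □

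## 7. Conclusions

We have proved the finite-size conjecture for quadratic random matching on the torus in every dimension $d\ge2$, together with expansions on the square and the three-dimensional cube. These locate the mean transport cost precisely enough to calibrate an ambiguity ball to a prescribed asymptotic confidence. The proof relies on the quadratic cost and on the uniform reference distribution. Second-order expansions for other exponents, nonuniform densities, and cubes of higher dimension are not covered and are natural next questions.

## 8. Appendix

This section contains the proofs postponed above.

### 8.1. Proofs of the deterministic estimates

*Proof of Lemma 4.1.* On almost every line parallel to the $i$th axis, $u_0$ and $u_1$ are differentiable at almost every point. Parametrize such a line by $t=x_i$ and let $w_j(t)$ be the restriction of $u_j$. Then $h=w_0-w_1$ on the line and $|w_j'(t)-t|\le K$.

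Let $G:=w_1^*-w_0^*$ be the difference of the one-dimensional conjugates. It is locally Lipschitz and $|G|\le M$. At a point $x$ of differentiability, put $p_j:=w_j'(t)$. Then

$$
U_0(x)-h(x)=\sup_z\{(z-x)\cdot T_0(x)-u_1(z)+u_1(x)\}.
$$

Restricting $z$ to the line gives $G(p_0)-h(x)$, and taking $z=x$ gives zero. With the symmetric argument,

$$
U_1(x)\le G(p_1)\le h(x)\le G(p_0)\le U_0(x).
$$

Let $\mathcal D$ be the set of $(t,p)$ with $t\in I$ and $p$ strictly between $w_0'(t)$ and $w_1'(t)$. Let $l(p)$ be the length of its section at height $p$. If $(t,p)\in\mathcal D$ and both conjugates are differentiable at $p$, then $t$ lies between $(w_0^*)'(p)$ and $(w_1^*)'(p)$, and $G'(p)(p_0-p_1)\ge0$. In particular, $l\le|G'|$ almost everywhere. The chain rule and Fubini's theorem give

$$
\int_I\big(\Theta(U_0)-\Theta(U_1)\big)\ge\iint_{\mathcal D}\Theta'(G(p))\,|G'(p)|\,dp\,dt\ge\min_{[-M,M]}\Theta'\int l(p)^2\,dp.
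$$

Moreover, $\int l=\int_I|\partial_ih|$, and $l$ vanishes outside an interval of length $|I|+2K$. Cauchy–Schwarz finishes the proof. ∎

*Proof of Lemma 4.2.* Work on a period cell $[0,2L]^d$, which changes integrals by the factor $2^d$. Set

$$
b:=\|\rho_0-\rho_1\|_1+\|\omega_0-\omega_1\|_1,\qquad X:=\sum_i\|\partial_ih\|_1,
$$

and choose $\Theta(z):=\operatorname{sign}(z)\ln(1+L^{d-2}|z|)$. Since $|H|\le CL^2$, the two transport identities give

$$
\int\big(\Theta(U_0)-\Theta(U_1)\big)\rho_0=\int\Theta(H)\,d(\omega_0-\omega_1)+\int\Theta(U_1)(\rho_1-\rho_0)\le Cb\ln L.
$$

Let $M(x')$ be the maximum of $|h|$ on the line in direction $i$ with transverse coordinate $x'$. As $h$ has mean zero, the $L^1$ Poincaré inequality yields

$$
\int M\,dx'\le(2L)^{-1}\|h\|_1+\|\partial_ih\|_1\le CX.
$$

Apply Lemma 4.1 with $|I|=2L$, $K=CL$, and $\min_{[-M,M]}\Theta'=(L^{2-d}+M)^{-1}$. Cauchy–Schwarz in $x'$ and summation over $i$ give $X^2\le CL(L+X)\,b\ln L$. This implies the stated bound. ∎

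*Proof of Lemma 4.3.* Let $K:=\|\nabla\varphi\|_\infty\le CL$. We may assume $K\ge1$. For $r\ge2K$, apply the operator $\nabla\Delta^{-1}P_{r^2}=-\int_{r^2}^\infty\nabla P_t\,dt$ to (4.1). By the hypotheses, (2.1), and (4.2):

- the term $\omega-\rho$ contributes at most $C\kappa$;
- the first divergence contributes at most $C(\kappa/L)K\ln L\le C\kappa\ln L$;
- the term with $S$ contributes at most $CK^2/r$.

Choosing $r=MK$ with a large constant $M=M(d)$, we obtain

$$
\|P_{M^2K^2}\nabla\varphi\|_\infty\le C\kappa\ln L+K/4. \tag{8.1}
$$

Suppose that the lemma fails, so that $K/(\kappa\ln L)\to\infty$ along a sequence of examples. In each one, choose $x_0$ with $|\nabla\varphi(x_0)|\ge3K/4$ and rescale:

$$
\phi(z):=K^{-2}\big(\varphi(x_0+Kz)-\varphi(x_0)\big).
$$

These functions are 1-Lipschitz. Along a subsequence they converge locally uniformly to some $\phi_\infty$, with $u:=|z|^2/2-\phi_\infty$ convex, and $\bar\rho$ converges to some $\rho_\infty>0$. The rescaled transport plans have displacement at most one. Along a further subsequence, they converge vaguely to a plan supported on the graph of $\partial u$.

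Both marginals of this plan equal $\rho_\infty\,dz$. For the first, this follows from $\kappa/L\le C\kappa/K\to0$. For the second, the rescaled measure $P_1\omega-\bar\rho$ is the divergence of a field bounded by $\kappa/K\to0$. The smoothing length $1/K$ tends to zero and the rescaled measures have uniformly bounded mass on unit balls, so $P_1$ does not affect the limit.

Since $u^*$ is differentiable almost everywhere, it follows that $|\partial u(E)|=|(\nabla u^*)^{-1}(E)|=|E|$ for every Borel set $E$. Thus $u$ is a convex Alexandrov solution of $\det D^2u=1$ on $\mathbb R^d$. By the Jörgens–Calabi–Pogorelov theorem [15, Section 4.3], every such solution is a quadratic polynomial. As $\nabla\phi_\infty$ is bounded, it is a constant vector.

By convexity, the gradients $\nabla\phi$ converge locally uniformly to this vector, whose norm is therefore at least $3/4$. They are bounded by one, so $P_{M^2}\nabla\phi(0)$ converges to the same vector. This contradicts (8.1). ∎

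### 8.2. Proofs of the probabilistic and spectral lemmas

*Proof of Lemma 2.1.* We use the tree description of transportation polytopes; compare [24]. Both sides are 1-Lipschitz in the cost for the uniform norm. We may therefore assume that there are finitely many source atoms $a$, with masses $\mu_a>0$, and that the costs $c_{aj}$ are rationally independent.

Call a spanning tree $\mathcal T$ of the complete bipartite graph of atoms and targets *tight* if some feasible dual solution achieves equality exactly on $\mathcal T$. By rational independence, no equality graph contains a cycle. Linear programming duality then shows that optimal plans are unique, and that a plan is optimal exactly when it is supported on a tight tree.

Let $I_a$ be the set of neighbors of $a$ in $\mathcal T$ and put $d_a:=|I_a|-1$, so that $\sum_ad_a=N-1$. The plans on $\mathcal T$ with first marginal $\mu$ form a product of simplices, with dimensions $d_a$ and masses $\mu_a$.

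The map to the second marginal is injective and preserves lattice volume. Indeed, joining one element of each $I_a$ to its other elements gives a spanning tree on the targets. The edge vectors of that tree are a basis of the integer vectors with zero sum.

The images for different tight trees cover the probability simplex and, by uniqueness, overlap in null sets. Hence $p$ lies in the image for $\mathcal T$ with probability

$$
(N-1)!\prod_a\frac{\mu_a^{d_a}}{d_a!}. \tag{8.2}
$$

Its conditional expected cost is $\sum_a\mu_a\bar c_a(\mathcal T)$, where $\bar c_a(\mathcal T)$ is the average of $c_{aj}$ over $j\in I_a$.

Now root $\mathcal T$ at an atom $a$, and send one unit from every atom to each of its children. This is the optimal plan with supplies $d_b+\mathbf 1_{b=a}$ and unit demands, and in it $a$ serves exactly $I_a$. So the vector $(d_b)$ determines $\mathcal T$. The numbers (8.2) are multinomial probabilities and sum to one, so every such vector occurs.

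Finally, let $(d_b)$ count the first $N-1$ samples and let $a$ be the last sample. In the optimal assignment, the average cost per unit paid by $a$ is $\bar c_a(\mathcal T)$. By exchangeability, its expectation is the left side of the identity. By (8.2), it is also the right side. ∎

*Proof of Lemma 5.1.* The bound on $\bar\rho$ follows from Bernstein's inequality. For the other condition, write

$$
\nabla\Delta^{-1}P_1(\omega-\bar\rho)(x)=\sum_im_i\,b(x,y_i),\qquad b(x,y):=-\sum_{k\ne0}\frac{e^{-|k|^2}}{|k|^2}\nabla e_k(x)\,e_k(y).
$$

The bounds on $e_k$ and orthonormality give

$$
|b|+|\nabla_xb|\le C,\qquad\int b(x,y)\,dy=0,\qquad\int|b(x,y)|^2\,dy\le C\ln L.
$$

Since $\mathbb E m_i^j\le j!$, Bernstein's inequality shows that, for fixed $x$, the sum exceeds $L^\varepsilon/2$ in norm with negligible probability. When $\bar\rho\le2$, it is $CV$-Lipschitz in $x$. A union bound over a grid of mesh $1/V$ proves the claim for $\mathbb P_n$. The claim for $\mathbb P_*$ follows because $n\notin\mathcal W$ has negligible probability. ∎

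*Proof of Lemma 5.3.* For $k\ne0$, write $q(k)=|k|^{-2}e^{-R^2|k|^2}+R^2r(Rk)$, where

$$
r(\xi):=\frac{1-e^{-|\xi|^2}}{|\xi|^2}-\frac1{|\xi|^2+e^{-2|\xi|^2}}.
$$

This is a Schwartz function with $r(0)=0$. By Poisson summation, its contribution is $R^2(L/2\pi R)^j\int_{\mathbb R^j}r$, up to a negligible error.

The first term contributes $L^2\int_v^\infty(\theta(t)-1)\,dt$, where $v:=R^2/L^2$ and

$$
\theta(t):=\sum_{n\in\mathbb Z^j}e^{-4\pi^2t|n|^2}=(4\pi t)^{-j/2}+O(e^{-c/t})\qquad(t\le1).
$$

Consequently, for a constant $A_j$,

$$
\int_v^\infty(\theta-1)\,dt=A_j+v+O(e^{-c/v})+\begin{cases}\dfrac{(4\pi)^{-j/2}\,v^{1-j/2}}{j/2-1},&j\ne2,\\[3mm]\dfrac{\ln(1/v)}{4\pi},&j=2.\end{cases}
$$

For $j\ne2$, split the Mellin integral

$$
\Gamma(z)(4\pi^2)^{-z}\zeta_j(z)=\int_0^\infty t^{z-1}(\theta(t)-1)\,dt
$$

at $v$ and continue it to $z=1$. This identifies $A_j=\zeta_j(1)/(4\pi^2)$. The term $L^2v=R^2$ cancels $q(0)$, which gives the stated formulas. ∎
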